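\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Dq}{D_{\operatorname{Qcoh}}}
\newcommand{\Db}{D^b_{\operatorname{coh}}}
\newcommand{\Kinf}{K^{\mathrm{inf}}}
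\newcommand{\Gen}[1]{\overline{\langle #1\rangle}}
\DeclareMathOperator{\perf}{perf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\REnd}{REnd}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Add}{Add}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\HN}{HN}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\tr}{tr}

\title[Optimal generation time, noncommutative algebras]{Optimal generation time\\ for noncommutative algebras over schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{noncommutative algebraic geometry, strong generators, Rouquier dimension, trace methods}
\subjclass[2020]{14A22 (primary), 14F08, 16E35, 18G80, 19D55}

\begin{document}

\begin{abstract}
De Deyn, Lank and Manali Rahul proved that the derived category of a quasi-coherent algebra over a quasi-compact separated scheme has a perfect strong $\oplus$-generator exactly when the algebra locally has finite global dimension. We find the optimal number of cones for coherent algebras over varieties. If the ground field is perfect and the global dimension is at most $n$, with $n\geq 2$ in positive characteristic, then one perfect complex builds the whole unbounded derived category in $n$ cones. No properness or projectivity is assumed. We prove corresponding bounds for smooth algebras that are not coherent, for arbitrary coefficient algebras, and for smooth families over $F$-finite regular rings.
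\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the number of cones needed to build the derived category of a sheaf of noncommutative algebras from a single perfect complex.

Write $\Gen{G}_{n+1}$ for the objects obtained from $G$ using shifts, small coproducts, direct summands and at most $n$ cones. One calls $G$ a \textit{strong $\oplus$-generator} if this is the whole category for some $n$. Allowing only finite coproducts gives $\langle G\rangle_{n+1}$. The \textit{Rouquier dimension} $\dim\mathcal T$ is the least $n$ such that $\mathcal T=\langle G\rangle_{n+1}$ for some $G$, see \cite{BV,Rouquier}.

For a ring $\Lambda$ of global dimension $n$ one has $D(\Lambda)=\Gen{\Lambda}_{n+1}$, see \cite{Christensen}. The qualitative half of this statement globalizes. Let $\cA$ be a quasi-coherent algebra over a quasi-compact separated scheme. Extending a theorem of Neeman \cite{Neeman}, De Deyn, Lank and Manali Rahul showed that $\Dq(\cA)$ has a perfect strong $\oplus$-generator if, and only if, $\cA$ has finite global dimension on an affine open cover \cite[Theorem A]{DLM}. Their argument spends cones at each gluing step and gives no explicit bound. We show that for algebras of geometric origin the affine bound holds globally.

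\subsection{Generation time}

\begin{introthm}\label{A}(see Corollary~\ref{cor:coherent})
Let $X$ be a separated scheme of finite type over a perfect field $k$, and let $\cA$ be a coherent $\cO_X$-algebra. Suppose $\cA(U_i)$ has global dimension at most $n$ for all members $U_i$ of an affine open cover. If $\operatorname{char}k>0$, assume $n\geq2$. Then there is a perfect complex $G$ such that
\[
\Dq(\cA)=\Gen{G}_{n+1}.
\]
In particular, $\dim\perf(\cA)\leq n$.
\end{introthm}

The bound is attained for each such $n$, by Corollary~\ref{C}. Theorem~\ref{A} is a case of a result that requires neither coherence nor a ground field. Say that $\cA$ is \textit{smooth of dimension $\leq n$} over a ring $R$ if, on an affine open cover, it is $R$-flat and has a resolution of length $\leq n$ by finitely generated projective bimodules.

\begin{introthm}\label{B}(see Theorems~\ref{thm:coefficients}, \ref{thm:Ffinite} and \ref{thm:zero})
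Let $X$ be a quasi-compact separated scheme over a commutative ring $R$. Let $\cA$ be a quasi-coherent $\cO_X$-algebra that is smooth of dimension $\leq n$ over $R$. In positive characteristic, assume $n\geq2$. In each of the following cases there is a perfect complex $G$ with the stated property.
\begin{enumerate}
\item If $R$ is $\Q$ or a perfect $\Fp$-algebra, and $\Lambda$ is any $R$-algebra of global dimension $\leq g$, then $\Dq(\cA\otimes_R\Lambda)=\Gen{G}_{n+g+1}$.
\item If $R$ is a field of characteristic $p$ or an $F$-finite regular ring, then $\Dq(\cA)=\Gen{G}_{n+\dim R+1}$.
\item If $R$ is a field of characteristic zero, $X$ is of finite type, and $\cA$ is locally finitely presented as an algebra, then $\Dq(\cA)=\Gen{G}_{n+1}$.
\end{enumerate}
\end{introthm}

The algebra $\Lambda$ need not be commutative or Noetherian. For affine space, (1) is the bound given by Hilbert's syzygy theorem.

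The proof exhibits the identity functor as a summand of a functor factoring through torsion modules over an auxiliary ring $\Pi$ of dimension $n+1$. To find such a functor one must realize a Hochschild class as a trace. We do this using the theorems of Goodwillie \cite{Goodwillie} and Dundas--Goodwillie--McCarthy \cite{DGM}, in the form given by Land and Tamme \cite{LT}. In characteristic zero $\Pi$ is a polynomial ring. In characteristic $p$ we construct a skew polynomial ring that does not lift modulo $p^2$, and this failure to lift is what removes the obstructions.

Several ideas have earlier sources. Realizing local cohomology classes by first-order deformations goes back to Green and Griffiths \cite{GG}. The relation between square-zero extensions and twisted endomorphisms is due to Dundas and McCarthy \cite{DM}. Saving one cone by finite representation type is in the spirit of the use of Dynkin quivers in \cite{BFK,Pirozhkov}. Obstructions to lifting wild automorphisms modulo $p^2$ were studied by Nakajima \cite{Nakajima}.

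\subsection{Azumaya algebras and orders}

For a smooth quasi-projective variety of dimension $d$, Rouquier proved $d\leq\dim\Db(X)\leq2d$ \cite{Rouquier}. Orlov conjectured that the lower bound is exact \cite{Orlov}, and Ballard and Favero extended the conjecture to Deligne--Mumford stacks \cite{BF}. The literature covers, among other cases, curves and orbifold curves \cite{Orlov,BGR}, quasi-affine schemes \cite{Olander}, toric varieties \cite{FH,HHL}, and rational and many ruled surfaces \cite{KP}. The introduction of \cite{KP} surveys these results. Our bounds give the following exact values.

\begin{introcor}\label{C}(see Corollary~\ref{cor:exact})
Let $k$ be a perfect field and $d\geq 0$, with $d\geq2$ if $\operatorname{char}k>0$.
\begin{enumerate}
\item Let $X$ be an integral separated scheme of finite type and dimension $d$ over $k$. Let $\cA$ be a coherent algebra with nonzero semisimple generic stalk and with global dimension $\leq d$ on an affine open cover. Then $\dim\perf(\cA)=d$.
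\item Let $\mathcal X$ be a smooth connected separated tame Deligne--Mumford stack of dimension $d$ over $k$ with quasi-projective coarse space. Then $\dim\Db(\mathcal X)=d$.
\item Let $R$ be an $F$-finite regular ring. Let $X\to\Spec R$ be quasi-compact, separated, surjective and smooth of pure relative dimension at least two. Then $\dim\Db(X)=\dim X$.
\end{enumerate}
\end{introcor}

Part (1) applies to every Azumaya algebra on a smooth variety, including $\cO_X$, and to noncommutative crepant resolutions. The cases we leave open are listed in Remark~\ref{rmk:limits}.

\subsection{Notation}

Modules are right modules unless indicated otherwise, and complexes are graded cohomologically. The categories $\Dq(\cA)$ and $\perf(\cA)$ are as in \cite{DLM}. For a dg algebra $S$ over a commutative ring $R$:
\begin{enumerate}
\item $D(S)$ is its derived category, and $\perf(S)$ consists of the compact objects,
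\item $S^e=S^{\op}\otimes_RS$, and bimodules are objects of $D(S^e)$,
\item $G^\vee=\RHom_S(G,S)$ for $G$ in $\perf(S)$.
\end{enumerate}
Tensor products of dg objects are derived. Unadorned ones are taken over the ground ring.

\section{Generation \& traces}

This section records the categorical tools, together with one estimate for skew polynomial rings.

\subsection{Generation}

Put $\Add(G)=\Gen{G}_1$. An exact functor $\Psi$ that preserves coproducts sends $\Gen{G}_m$ into $\Gen{\Psi G}_m$. If $G$ is compact, then the compact objects of $\Gen{G}_m$ lie in $\langle G\rangle_m$ \cite[Proposition 2.2.4]{BV}.

Given commuting automorphisms $\alpha_1,\dots,\alpha_n$ of a ring $O$, write $O[y;\alpha]$ for the skew polynomial ring on commuting variables $y_1,\dots,y_n$ with $y_ic=\alpha_i(c)y_i$. Its opposite ring has the same form when $O$ is commutative.

\begin{lemma}\label{lem:level}
Let $O$ be a principal ideal domain over a field $F$, and let $x\in O$ satisfy $O/(x)=F$. Let $\Pi=O[y;\alpha]$, where $\alpha_1,\dots,\alpha_n$ are $F$-linear and preserve $(x)$. Let $\Lambda$ be an $F$-algebra of global dimension $\leq g$. Put
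\[
V=\bigoplus_{j=1}^mO/(x^j),\qquad P_m=\Lambda\otimes_F(V\otimes_O\Pi).
\]
Every object $W$ of $D(\Lambda\otimes_F\Pi)$ whose cohomology is killed by $x^m$ belongs to $\Gen{P_m}_{n+g+1}$.
\end{lemma}

\begin{proof}
The graded algebra $E=\Ext^*_O(V,V)$ is finite dimensional, with $E/\operatorname{rad}E=F^m$. Each $\alpha_i$ acts semilinearly on $V$, and hence acts on $E$. The graded endomorphism ring of $P_m$ is $(\Lambda\otimes_FE)[y;\alpha]$.

Consider the module $N=\Hom^*(P_m,W)=\Hom^*_O(V,W)$ over this ring. In $D(O)$, the object $W$ is the sum of its shifted cohomology modules, and these are sums of modules $O/(x^j)$ with $j\leq m$. So $N$ is projective over $E$. If $N'$ is a graded $\Lambda\otimes_FE$-module killed by $\operatorname{rad}E$, it follows that
\[
\Ext^i_{\Lambda\otimes E}(N,N')=\Ext^i_{\Lambda^m}(N\otimes_EF^m,N')=0\quad\text{for }i>g.
\]
Since the radical is nilpotent, $N$ has projective dimension $\leq g$ over $\Lambda\otimes_FE$. Each skew variable adds at most one. Thus $N$ has projective dimension $\leq n+g$ over the graded endomorphism ring of $P_m$.

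Starting from $W_0=W$, choose triangles $W_{i+1}\to Q_i\to W_i$ with $Q_i\in\Add(P_m)$ and $\Hom^*(P_m,Q_i)\to\Hom^*(P_m,W_i)$ surjective. Then $\Hom^*(P_m,W_{n+g})$ is projective. As $P_m$ is compact, some map from an object of $\Add(P_m)$ to $W_{n+g}$ induces an isomorphism on $\Hom^*(P_m,-)$. Its cone has $x$-power torsion cohomology and is annihilated by $\RHom_O(O/(x),-)$, so it is zero. Hence $W_{n+g}\in\Add(P_m)$, which proves the claim.
\end{proof}

\subsection{Traces}

For an $S$-bimodule $M$ put $\HH(S,M)=S\otimes_{S^e}M$ and $\HH_i=H^{-i}\HH$. For $G\in\perf(S)$, the evaluation map $G^\vee\otimes G\to S$ induces the \textbf{trace}
\[
\tr_G\colon\RHom_S(G,G\otimes_SM)=(G^\vee\otimes G)\otimes_{S^e}M\longrightarrow\HH(S,M).
\]
The algebra $S$ is \textbf{smooth} if it is perfect as a bimodule. In that case $S^!=\RHom_{S^e}(S,S^e)$ satisfies
\begin{equation}\label{eq:dual}
N\otimes_{S^e}S^!\cong\RHom_{S^e}(S,N),
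\end{equation}
naturally in the bimodule $N$.

Let $\kappa$ be $\Q$ or a perfect $\Fp$-algebra. For $\kappa$-linear categories, let $\Kinf$ be the fibre of the Chern character $K\otimes\Q\to\HN$ in the first case, and of the cyclotomic trace $K\to\TC$ in the second. Here $K$ is nonconnective $K$-theory and $\HN$ is negative cyclic homology. Both maps refine the Dennis trace $[P]\mapsto\tr_P(\mathrm{id})\in\HH_0$.

\begin{theorem}(\cite{Goodwillie,DGM}, see \cite[Theorem B and the paragraph preceding it]{LT})\label{thm:DGM}
The functor $\Kinf$ sends Verdier localization sequences, up to summands, to fibre sequences. If a map of dg $\kappa$-algebras with cohomology in degrees $\leq0$ is surjective with nilpotent kernel on $H^0$, then it induces an equivalence on $\Kinf$.
\end{theorem}

In characteristic $p$ we also use the following standard facts, see \cite[\S II.4 and \S IV.4]{NS} and \cite[\S6]{BMS}. The circle group is denoted $\mathbb T$.
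\begin{enumerate}
\item[(T1)] $\THH_*(\Fp)=\Fp[\sigma]$ with $|\sigma|=2$. For a bimodule $M$ over a $\kappa$-algebra $S$, one has $\HH(S,M)=\THH(S,M)\otimes_{\THH(\Fp)}\Fp$.
\item[(T2)] $\TC$ is the fibre of $\varphi-\mathrm{can}\colon\TC^-=\THH^{h\mathbb T}\to(\THH^{tC_p})^{h\mathbb T}$. The class $\sigma$ lifts to $\tilde\sigma\in\TC^-_2(\Fp)$, and $\varphi(\tilde\sigma)$ is invertible.
\item[(T3)] For a ring $\Pi$ and a discrete bimodule $I$, the Pontryagin dual of $\THH_2(\Pi,I)$ is the second Mac Lane cohomology of $\Pi$ with values in the Pontryagin dual $I^*$. This group naturally classifies the square-zero ring extensions of $\Pi$ by $I^*$, see \cite{MacLane,PW}.
\end{enumerate}

\section{Algebras over schemes}

We translate sheaves of algebras into dg algebras. Let $Y$ be a quasi-compact separated $R$-scheme, and let $\cB$ be a quasi-coherent $\cO_Y$-algebra that is flat over $R$.

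By \cite[\S3]{DLM}, $\Dq(\cB)$ has a perfect compact generator $P$. For a quasi-compact open $U$ put $S_U=\REnd(P|_U)$, and call $S=S_Y$ a \textbf{model} of $\cB$. Computing with a $K$-injective representative of $P$, we see that global functions on $Y$ act centrally on $S$. As $P|_U$ is a compact generator, $\Dq(\cB|_U)\cong D(S_U)$. Restriction to $U$ corresponds to $-\otimes_SS_U$. Pushforward corresponds to restriction of scalars, which is therefore fully faithful.

Let $Z\subseteq Y$ be closed with quasi-compact complement. The subcategory $D_Z(S)$ of objects supported on $Z$ is generated by one perfect object $Q$ \cite[\S3]{DLM}. Write $\perf_Z(S)$ for its perfect objects, and put
\[
\Gamma_Z=Q^\vee\otimes_{\REnd(Q)}Q.
\]
The functor $-\otimes_S\Gamma_Z$ is local cohomology along $Z$. If $Z$ is cut out by finitely many global functions, one can take for $Q$ their Koszul complex on $S$, and $\Gamma_Z$ is their stable Koszul complex.

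The object $P^\vee\boxtimes P$ is a compact generator of $\Dq(Y\times_RY,\cB^{\op}\boxtimes\cB)$, by the argument of \cite[Lemma 3.4.1]{BV}. By the K\"unneth formula its endomorphism algebra is $S^e$. So each $S$-bimodule corresponds to a complex on $Y\times_RY$, its \textbf{kernel}. The kernel of $S$ is $\Delta_*\cB$. Restriction of kernels to $U\times V$ corresponds to $S_U\otimes_S-\otimes_SS_V$. Dualizing a perfect bimodule corresponds to dualizing its kernel and exchanging the factors.

\begin{definition}
An $S$-bimodule is \textbf{local} if its kernel is supported on the diagonal. It is \textbf{connective} if its kernel has no cohomology sheaves in positive degrees.
\end{definition}

\begin{lemma}\label{lem:local}
Let $M$ be a local bimodule, and put $M_U=S_U\otimes_SM\otimes_SS_U$. The maps $S_U\otimes_SM\to M_U$ and $M\otimes_SS_U\to M_U$ are isomorphisms.
\end{lemma}

\begin{proof}
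On $U\times Y$ the kernel is supported on $\Delta(U)$. This set is closed because $Y$ is separated, and it lies in $U\times U$. So the kernel on $U\times Y$ is the derived pushforward of its restriction to $U\times U$. The second map is handled symmetrically.
\end{proof}

\begin{example}\label{ex:product}
Suppose $R$ contains a field $F$. Let $C$ be a commutative $F$-algebra, $\Pi$ a $C$-algebra, and $\Theta$ an ordinary $\Pi$-bimodule on which $C$ acts centrally. Then $S\otimes_F\Pi$ is a model of the algebra $\cB\boxtimes\Pi$ on $Y\times_F\Spec C$. If $M$ is local and connective, then so is $M\otimes_F\Theta$, since its kernel is an external product.
\end{example}

\begin{definition}
The algebra $\cB$ is \textbf{smooth of dimension $\leq n$} over $R$ if $Y$ has an affine open cover $\{U_i\}$ such that each $\cB(U_i)$ has a resolution of length $\leq n$ by finitely generated projective $\cB(U_i)^e$-modules.
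\end{definition}

\begin{lemma}\label{lem:smooth}
If $\cB$ is smooth of dimension $\leq n$ over $R$, then $S$ is smooth and $S^![n]$ is local and connective.
\end{lemma}

\begin{proof}
The kernel $\Delta_*\cB$ is perfect on each $U_i\times U_i$, and it vanishes off the closed diagonal. Hence it is perfect. Its dual is supported on the diagonal and has no cohomology above degree $n$.
\end{proof}

\begin{lemma}\label{lem:coherent}
Let $Y$ be of finite type over a perfect field $k$, and let $\cB$ be coherent with global dimension $\leq n$ on an affine open cover. Then $\cB$ is smooth of dimension $\leq n$ over $k$.
\end{lemma}

\begin{proof}
Put $A=\cB(U_i)$. Since $A^e$ is a Noether algebra, it suffices to bound the flat dimension of $A$ over $A^e$. Separable algebraic base change does not increase weak global dimension, so we may assume $k$ is algebraically closed. A simple $A^e$-module is then a tensor product $V\otimes_kV'$ of finite dimensional simple modules. We have $\Tor^{A^e}_{n+1}(A,V\otimes V')=\Tor^A_{n+1}(V',V)=0$. For a finitely generated module over a Noether algebra, this vanishing against all simple modules implies projective dimension $\leq n$.
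\end{proof}

\section{Key ingredients}

In this section the ground ring $\kappa$ is $\Q$ or a perfect $\Fp$-algebra, and $F$ is its prime field. We first show that certain Hochschild classes are traces. We then construct the auxiliary ring and factor the diagonal through it.

\subsection{Realizing classes as traces}

Write $T\ltimes N$ for the trivial square-zero extension of a dg algebra $T$ by a bimodule $N$. If $\kappa=\Q$, call every class in $\HH_{-1}(T,N)$ \textbf{admissible}. In characteristic $p$, call a class admissible if it lifts to an element of $\THH_{-1}(T,N)$ killed by $\sigma$.

\begin{lemma}\label{lem:trace}
Suppose $\Kinf(T\ltimes N)\to\Kinf(T)$ is an equivalence. Then every admissible class $\xi\in\HH_{-1}(T,N)$ is the trace of a morphism $G\to G\otimes_TN[1]$ for some $G\in\perf(T)$.
\end{lemma}

\begin{proof}
Put $T'=T\ltimes N$, regard $\xi$ as a class in $\HH_{-1}(T',T')$, and let $\mathsf B$ be Connes' operator. We first find $P\in\perf(T')$ with
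\begin{equation}\label{eq:chern}
\tr_P(\mathrm{id})=c\,\mathsf B\xi\quad\text{for some }c\in F^\times.
\end{equation}

Suppose $\kappa=\Q$. Connes' operator factors through $\HN_0$, so $\mathsf B\xi$ lifts to a class in $\HN_0(T')$ that maps to zero in $\HN_0(T)$. By hypothesis, the boundary of this class in $\Kinf_{-1}(T')$ vanishes. It therefore comes from $K_0(T')\otimes\Q$. Every element of $K_0(T')$ is the class of an object, and \eqref{eq:chern} follows.

Suppose $\kappa$ has characteristic $p$, and lift $\xi$ to $\xi'$ with $\sigma\xi'=0$. Grade $T'$ by giving $N$ weight one. The weight one summand of $\THH(T')$ is the induced $\mathbb T$-equivariant $\THH(\Fp)$-module on $\THH(T,N)$. Its homotopy fixed points are $\Sigma\THH(T,N)$, on which $\tilde\sigma$ acts as $\sigma$. Thus $\xi'$ defines a class $b\in\TC_0^-(T')$ with $\tilde\sigma b=0$, and the image of $b$ in $\HH_0$ is $\pm\mathsf B\xi$.

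The Tate construction vanishes on induced objects, so $\mathrm{can}(b)=0$. Also $\varphi(\tilde\sigma)\varphi(b)=0$, so $\varphi(b)=0$ by (T2). Hence $b$ lifts to $\TC_0(T')$. Using the splitting $T\to T'$, choose a lift that maps to zero in $\TC_0(T)$. By hypothesis it comes from $K_0(T')$, which gives \eqref{eq:chern}.

Now the projection $d\colon T'\to N$ is a derivation, so it defines a bimodule morphism $\delta\colon T'\to N[1]$. Consider the composite
\[
\iota\colon\HH(T',T')\xrightarrow{\delta}\HH(T',N[1])\longrightarrow\HH(T,N[1]).
\]
By naturality of traces, $\iota(\tr_P(\mathrm{id}))$ is the trace of the morphism $G\to G\otimes_TN[1]$ adjoint to $P\otimes\delta$, where $G=P\otimes_{T'}T$.

On normalized Hochschild chains, $\iota$ is the cap product
\[
a_0[a_1|\cdots|a_j]\longmapsto\pm\,\bar a_0\,d(a_1)[\bar a_2|\cdots|\bar a_j],
\]
where a bar denotes the image in $T$. For $m\in N$ and $a_i\in T$, the only term of $\mathsf B(m[a_1|\cdots|a_j])$ not killed by $\iota$ is $1[m|a_1|\cdots|a_j]$. Hence $\iota\mathsf B\xi=\pm\xi$. Rescaling the morphism finishes the proof.
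\end{proof}

\begin{lemma}\label{lem:nil}
Let $S$ be a model of $(Y,\cB)$ and let $M$ be a local connective bimodule. Let $Q$ be a perfect generator of $D_Z(S)$. Put $T=\REnd(Q)$ and $N=\RHom_S(Q,Q\otimes_SM)$. Then $\Kinf(T\ltimes N)\to\Kinf(T)$ is an equivalence.
\end{lemma}

\begin{proof}
For each quasi-compact open $U$ put $S'_U=S_U\ltimes M_U$, and write $S'=S'_Y$. By Lemma~\ref{lem:local}, $S'_U=S'\otimes_SS_U$. Consequently $E\otimes_{S'}S'_U=E\otimes_SS_U$ for every $S'$-module $E$. So $D(S'_U)$ is the full subcategory of those $S'$-modules whose underlying $S$-module lies in $D(S_U)$.

For $U'\subseteq U$, the functor $D(S'_U)\to D(S'_{U'})$ is therefore a localization. Its kernel $\mathcal N(U,U')$ consists of the modules whose underlying complex on $U$ is supported on $U\setminus U'$. It is generated by the module induced from a perfect generator with that support. By \cite[Theorem 2.1]{Neeman92},
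\[
\mathcal N(U,U')^c\to\perf(S'_U)\to\perf(S'_{U'})
\]
is a localization sequence up to summands. Base change along $S'\to S$ maps it to the corresponding sequence for $M=0$. Apply $\Kinf$ and take the fibres of this map. Theorem~\ref{thm:DGM} gives a fibre sequence
\[
\mathcal F(U,U')\to\mathcal F(U)\to\mathcal F(U').
\]

We show that $\mathcal F(U)=0$ by induction on the number of affines covering $U$. If $U$ is affine, use the generator $\cB|_U$. It shows that $S'_U$ is Morita equivalent to the trivial extension of $\cB(U)$ by a complex in degrees $\leq0$, so Theorem~\ref{thm:DGM} applies.

In general write $U=U'\cup V$, where $V$ is affine and $U'$ is covered by fewer affines. By separatedness, so is $V\cap U'$. Complexes on $U$ and on $V$ supported on $U\setminus U'$ have the same pushforwards to $Y$. Thus $\mathcal N(U,U')$ and $\mathcal N(V,V\cap U')$ are the same subcategory of $D(S')$, and likewise for $M=0$. By induction $\mathcal F(U,U')=\mathcal F(V,V\cap U')=0$, whence $\mathcal F(U)=0$.

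It follows that $\mathcal F(Y,Y\setminus Z)=0$. This is the claim, because the generator $Q\otimes_SS'$ of $\mathcal N(Y,Y\setminus Z)$ has endomorphism algebra $T\ltimes N$.
\end{proof}

\begin{proposition}\label{prop:realize}
Let $S$, $Z$ and $M$ be as in Lemma~\ref{lem:nil}. Let $\xi$ be an admissible class in
\[
\HH_{-1}(S,\Gamma_Z\otimes_SM)=H^1(\Gamma_Z\otimes_{S^e}M).
\]
There exist $G\in\perf_Z(S)$ and a bimodule morphism $\varepsilon\colon G^\vee\otimes G\to\Gamma_Z$ such that $\xi$ lies in the image of $H^1(\varepsilon\otimes_{S^e}M)$.
\end{proposition}

\begin{proof}
We have $\Gamma_Z=Q^\vee\otimes_TQ$ and $N=Q\otimes_SM\otimes_SQ^\vee$. Cyclic invariance identifies $\HH(S,\Gamma_Z\otimes_SM)$ with $\HH(T,N)$, and likewise for $\THH$. By Lemmas~\ref{lem:trace} and \ref{lem:nil}, $\xi$ is a trace on some $G_0\in\perf(T)$. Take $G=G_0\otimes_TQ$. The morphism $\varepsilon$ is obtained by applying $Q^\vee\otimes_T-\otimes_TQ$ to the evaluation map $G_0^\vee\otimes G_0\to T$.
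\end{proof}

\subsection{The auxiliary ring}

In characteristic zero put
\[
O=\Q[x],\qquad \Pi=C=\Theta=O[y_1,\dots,y_n],\qquad\fm=(x,y_1,\dots,y_n).
\]
In characteristic $p$ we need a supply of classes killed by $\sigma$. It comes from the next lemma.

\begin{lemma}\label{lem:nolift}
There is a faithful action of $\langle\alpha\rangle\times\langle\beta\rangle=\Z/p^2\times\Z/p$ on $\Fp[[x]]$ such that $\alpha$ and $\beta$ have no commuting lifts to $(\Z/p^2)[[x]]$.
\end{lemma}

\begin{proof}
We use ramification theory as in \cite[Chapter IV]{Serre}. Let $L_1$ be the cyclic extension of $L_0=\Fp((\varpi))$ of degree $p^2$ given by the Witt vector $(\varpi^{-1},0)$. Its upper breaks are $1$ and $p$. Let $L_2/L_0$ be an Artin--Schreier extension with break $p+1$. Then $L=L_1L_2$ has Galois group $\langle\alpha\rangle\times\langle\beta\rangle$, where $\alpha$ fixes $L_2$ and $\beta$ fixes $L_1$.

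The upper numbering is compatible with quotients. Hence the upper breaks of $L/L_0$ are $1,p,p+1$, with ramification groups $\langle\alpha,\beta\rangle$, $\langle\alpha^p,\beta\rangle$ and $\langle\beta\rangle$. In particular $L/L_0$ is totally ramified, say $L=\Fp((x))$ with valuation $v$. The lower breaks are $1$, $\ell=p^2-p+1$ and $\ell+p^2$. Hilbert's formula for the different gives
\[
v(d\varpi/dx)=2(p^3-p^2)+(\ell+1)(p^2-p)+(\ell+p^2+1)(p-1).
\]
Therefore
\begin{equation}\label{eq:different}
v(d\varpi/dx)+\ell+1=p^2(\ell+3p-2)\not\equiv0\pmod{p^3}.
\end{equation}

Suppose $\tilde\alpha$ and $\tilde\beta$ are commuting lifts. Then $\tilde\alpha^{p^2}=\mathrm{id}+p\,w$ for a derivation $w$ of $\Fp[[x]]$ that commutes with $\alpha$ and $\beta$. We claim that $v(w(x))=\ell+1$. Granting this, $w(\varpi)=(d\varpi/dx)\,w(x)$ is a nonzero element of $L_0$. Its valuation is divisible by $p^3$, which contradicts \eqref{eq:different}.

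To prove the claim, put $\gamma=\alpha^p$ and $\tilde\gamma=\tilde\alpha^p$. Write $\tilde\alpha(x)=pa+(1+pb)x+cx^2+\cdots$. The $j$-th iterate of this series has constant term $jpa$. The linear coefficient of the $p$-th iterate is $\prod_{j=0}^{p-1}(1+pb+2cjpa)=1$. Thus $\tilde\gamma(x)\equiv x\pmod{x^2}$.

Since $\gamma$ has break $\ell$, there is an element $h\in L$ with $v(h)=-\ell$ and $\gamma h=h+1$. Lift it to $\tilde h\in x^{-\ell}(\Z/p^2)[[x]]$. Then $\tilde\gamma\tilde h=\tilde h+1+pu$, and the preceding congruence gives $v(u)\geq1-\ell$. Iterating,
\[
w(h)=1+\sum_{j=0}^{p-1}\gamma^ju=1+(\gamma-1)^{p-1}u.
\]
The operator $\gamma-1$ raises valuations by at least $\ell$, so $w(h)$ is a unit. As $p\nmid\ell$, we have $v(dh/dx)=-\ell-1$. This proves the claim.
\end{proof}

In characteristic $p$, for $n\geq2$, put $O=\Fp[[x]]$ and let $\Pi$ be the skew polynomial ring in $y_1,\dots,y_n$ for the automorphisms $\alpha,\beta,\mathrm{id},\dots,\mathrm{id}$. It is finite and free over the central subring
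\[
C=\Fp[[\varpi]][y_1^{p^2},\dots,y_n^{p^2}].
\]
Put $\fm=(\varpi,y_1^{p^2},\dots,y_n^{p^2})$ and
\[
\Theta=\Hom_C(\Pi,C),\qquad I=\Theta\otimes_CH^{n+1}_{\fm}(C).
\]
By Matlis duality, $I^*$ is the completion $\widehat\Pi=\prod_{a\in\mathbb N^n}Oy^a$. The central element $1\in\widehat\Pi$ gives a functional $\zeta$ on $I/[\Pi,I]=\THH_0(\Pi,I)$.

\begin{lemma}\label{lem:eta}
There is a class $\eta\in\THH_0(\Pi,I)$ with $\sigma\eta=0$ and $\zeta(\eta)=1$.
\end{lemma}

\begin{proof}
Otherwise $\zeta=\lambda\circ\sigma$ for a functional $\lambda$ on $\THH_2(\Pi,I)$. By (T3), $\lambda$ gives a square-zero ring extension
\[
0\to\widehat\Pi\to E\xrightarrow{\pi}\Pi\to0.
\]
Its pullback to $\Fp\subseteq\Pi$ is classified by the restriction of $\lambda$ to $\THH_2(\Fp,I)=\sigma I$, that is, by $\zeta$. An extension of $\Fp$ is also classified by the element $p\cdot1$ of its kernel. By naturality these two invariants agree up to a scalar in $\Fp^\times$. After rescaling $\lambda$, we therefore have $p\cdot1_E=1\in\widehat\Pi$.

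Put $E_a=\pi^{-1}(Oy^a)/\prod_{b\neq a}Oy^b$. Multiplication in $E$ makes $\bigoplus_aE_a$ a graded ring. There are exact sequences $0\to Oy^a\to E_a\to Oy^a\to0$, in which multiplication by $p$ identifies the quotient with the submodule.

The commutator on $E_0$ defines an alternating biderivation of $O$. This vanishes because $O=O^p[x]$. So $E_0$ is commutative, and lifting $x$ identifies it with $(\Z/p^2)[[x]]$.

Each $E_a$ is a free left $E_0$-module on any lift of $y^a$. Choose lifts $\tilde y_1,\tilde y_2$. The rules $\tilde y_1c=\tilde\alpha(c)\tilde y_1$ and $\tilde y_2c=\tilde\beta(c)\tilde y_2$ define lifts of $\alpha$ and $\beta$. These commute, because $\tilde y_1\tilde y_2$ and $\tilde y_2\tilde y_1$ differ by a unit of $E_0$. This contradicts Lemma~\ref{lem:nolift}.
\end{proof}

\subsection{Factoring the diagonal}

\begin{proposition}\label{prop:factor}
Let $X$ be a quasi-compact separated $\kappa$-scheme, and let $\cA$ be a quasi-coherent algebra with model $B$.
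\begin{enumerate}
\item Suppose $\cA$ is smooth of dimension $\leq n$ over $\kappa$, with $n\geq2$ in characteristic $p$. There is an object $G\in\perf(B\otimes_F\Pi)$, supported on $V(\fm)$, such that the bimodule $B$ is a summand of $(G\otimes_\Pi\Theta\otimes_\Pi G^\vee)[n+1]$.
\item Suppose $\kappa=\Q$ and $\cA$ is smooth of dimension $\leq n+e$. Let $t_1,\dots,t_e\in\Gamma(X,\cO_X)$, and put $\Pi[z]=\Pi[z_1,\dots,z_e]$. There is an object $G\in\perf(B\otimes\Pi[z])$, supported on $V(\fm,z_1-t_1,\dots,z_e-t_e)$, such that $B$ is a summand of $(G^\vee\otimes_{\Pi[z]}G)[n+e+1]$.
\end{enumerate}
In (1), the tensor product is taken after extending $\Pi$ and $\Theta$ from $F$ to $\kappa$.
\end{proposition}

\begin{proof}
In characteristic zero, (1) is the case $e=0$ of (2). We treat the two remaining cases together. In (2), write $\Pi$ and $\Theta$ for $\Pi[z]$. In characteristic $p$, put $e=0$. Let $r=n+e+1$ and $S=B\otimes_F\Pi$, and let $Z$ be the support in the statement.

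By Lemma~\ref{lem:smooth} and Example~\ref{ex:product}, the bimodule $M=B^![r-1]\otimes_F\Theta$ is local and connective. Define
\[
q\colon D(S^e)\to D(B^e),\qquad q(N)=N\otimes_{\Pi^{\op}\otimes_F\Pi}\Theta.
\]
By \eqref{eq:dual}, there is a natural identification
\[
H^1(N\otimes_{S^e}M)=\Hom_{B^e}(B,q(N)[r]).
\]
It suffices to find an admissible class $\xi\colon B\to q(\Gamma_Z)[r]$ that is a split monomorphism. Indeed, by Proposition~\ref{prop:realize} such a class factors through $q(G^\vee\otimes G)[r]$, which is the bimodule in the statement.

In (2), $S$ is a polynomial ring over $B$ in the $r$ central variables $x$, $y_i$ and $z_j-t_j$. So $\Gamma_Z=(B\otimes H)[-r]$, where $H$ is the top local cohomology of the polynomial ring over $\Q$ in these variables. Thus $B$ is a summand of $\Gamma_Z[r]$ as a $B$-bimodule. The ring $\Pi$ acts centrally on $B\otimes H$, so the natural map $\Gamma_Z\to q(\Gamma_Z)$ of $B$-bimodules has a retraction. This gives $\xi$, and over $\Q$ every class is admissible.

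In characteristic $p$ we have $\Gamma_Z\otimes_SM=(B^!\otimes_FI)[-1]$ and $q(\Gamma_Z)[r]=B\otimes_F\HH(\Pi,I)$. Moreover,
\[
\THH(S,B^!\otimes_FI)=\THH(B,B^!)\otimes_{\THH(\Fp)}\THH(\Pi,I).
\]
As a $\THH(\Fp)$-module, $\Fp$ is the cofibre of $\sigma$. Lemma~\ref{lem:eta} therefore provides module maps
\[
\Fp\xrightarrow{\eta}\THH(\Pi,I)\longrightarrow\HH(\Pi,I)\xrightarrow{\zeta}\Fp
\]
whose composite is an equivalence. Tensor them with $\THH(B,B^!)$ and use (T1). We obtain maps
\[
\HH(B,B^!)\longrightarrow\THH(S,B^!\otimes_FI)\longrightarrow\HH(S,B^!\otimes_FI)\xrightarrow{1\otimes\zeta}\HH(B,B^!)
\]
whose composite is again an equivalence.

Choose a class on the left that maps to $\mathrm{id}_B\in\Hom_{B^e}(B,B)=\HH_0(B,B^!)$. Let $\xi$ be its image in the third term. It is admissible, because $\sigma$ kills the homotopy groups of the first term. It is a split monomorphism, because $(1\otimes\zeta)\circ\xi=\mathrm{id}_B$.
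\end{proof}

\begin{remark}\label{rmk:finite}
The object $G$ lies in the thick subcategory generated by the Koszul complex defining its support. So the defining functions act nilpotently on $G$ and $G^\vee$. In (1) it also follows that $G$ is perfect over $B$, and that $G\otimes_\Pi\Theta\otimes_\Pi G^\vee$ is perfect over $B^e$. Indeed, both statements hold when $G$ is the Koszul complex, since $\Pi/\fm\Pi$ and $\Theta/\fm\Theta$ are finite dimensional over $F$.
\end{remark}

\section{Applications}

\subsection{Generation time}

Throughout, $X$ is quasi-compact and separated over $R$, and $\cA$ is smooth of dimension $\leq n$ over $R$ with model $B$. In positive characteristic we assume $n\geq2$.

\begin{theorem}\label{thm:coefficients}
Suppose $R$ is $\Q$ or a perfect $\Fp$-algebra, and let $\Lambda$ be an $R$-algebra of global dimension $\leq g$. Then $\Dq(\cA\otimes_R\Lambda)=\Gen{G'}_{n+g+1}$ for some perfect $G'$.
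\end{theorem}

\begin{proof}
Extending a compact generator along $R\to\Lambda$ identifies the category with $D(B\otimes_R\Lambda)$. Take $G$ from Proposition~\ref{prop:factor}(1), and consider the functor
\[
\Psi=G\otimes_{R\otimes_F\Pi}-\colon D(\Lambda\otimes_F\Pi^{\op})\longrightarrow D(B\otimes_R\Lambda).
\]
Let $E$ be an object of the target, and apply $E\otimes_B-$ to the retraction of bimodules. This shows that $E$ is a summand of $\Psi(W)$, where
\[
W=\Theta\otimes_\Pi(E\otimes_BG^\vee)[n+1].
\]
By Remark~\ref{rmk:finite}, and because $C$ acts centrally on $\Theta$, there is an integer $m$ independent of $E$ such that $x^m$ kills $H^*(W)$. Lemma~\ref{lem:level}, applied to $\Pi^{\op}$, gives $E\in\Gen{\Psi(P_m)}_{n+g+1}$.

Finally, $\Psi(P_m)$ is the sum of the cones of $x^j$ on $G\otimes_R\Lambda$ for $1\leq j\leq m$. It is perfect because $G$ is perfect over $B$.
\end{proof}

\begin{theorem}\label{thm:Ffinite}
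Suppose $R$ is a field of characteristic $p$ or an $F$-finite regular ring. Then $\Dq(\cA)=\Gen{G'}_{n+\dim R+1}$ for some perfect $G'$.
\end{theorem}

\begin{proof}
The perfection $\kappa$ of $R$ is a filtered union of finite faithfully flat $R$-algebras $R'$ of global dimension $\dim R<\infty$. For a field these are the finite purely inseparable extensions. Otherwise they are the rings $R^{1/p^i}$, by Kunz's theorems \cite{Kunz69,Kunz76}.

Apply Proposition~\ref{prop:factor}(1) to $\cA\otimes_R\kappa$. By Remark~\ref{rmk:finite}, its conclusion involves only finitely many perfect objects, morphisms between them, and identities among those morphisms. So $G$, its support condition and the retraction all descend to some $R'$.

The proof of Theorem~\ref{thm:coefficients} uses only these data. With $\Lambda=R'$ it gives $D(B\otimes_RR')=\Gen{G'}_{n+\dim R+1}$ with $G'$ perfect. Now restrict scalars to $B$. The object $G'$ remains perfect, and every $E\in D(B)$ is a summand of $E\otimes_RR'$.
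\end{proof}

In characteristic zero, Proposition~\ref{prop:factor} is available only over $\Q$, where each transcendental parameter raises the dimension by one. Taylor expansion in the parameters removes this excess.

\begin{theorem}\label{thm:zero}
Suppose $R=k$ is a field of characteristic zero, $X$ is of finite type, and $\cA$ is locally finitely presented as an algebra. Then $\Dq(\cA)=\Gen{G'}_{n+1}$ for some perfect $G'$.
\end{theorem}

\begin{proof}
\textit{Step 1: descent.} The pair $(X,\cA)$ and its affine cover descend to a finitely generated subfield $K_1\subseteq k$. By faithful flatness, the descended algebra is smooth of dimension $\leq n$ over $K_1$. Let $t_1,\dots,t_e$ be a transcendence basis of $K_1$, and put $K=\Q(t_1,\dots,t_e)$. The ring $K_1\otimes_\Q K_1$ is regular of dimension $e$, so the descended algebra is smooth of dimension $\leq n+e$ over $\Q$.

Its base change along $K\to k$ contains $(X,\cA)$ as an open and closed piece. Changing notation, let $B$ be a model of the descended algebra. It suffices to prove the claim for $D(B\otimes_Kk)$. Below, unadorned tensor products are over $\Q$.

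Take $G$ from Proposition~\ref{prop:factor}(2). Every $E\in D(B\otimes_Kk)$ is a summand, in $D(B\otimes k)$, of $W\otimes_{\Pi[z]}G$, where
\[
W=E\otimes_BG^\vee[n+e+1]\in D(k\otimes\Pi[z]).
\]
Put
\[
u_j=z_j-t_j\in B\otimes\Pi[z],\qquad v_j=z_j-t_j\in k\otimes\Pi[z],\qquad w_j=t_j\otimes1-1\otimes t_j\in K\otimes k.
\]
The two actions of $K$ on $E$ agree, so $v_j$ acts on $W$ through the action of $u_j$ on $G^\vee$. Hence $x^m$ and the $v_j^m$ kill $H^*(W)$, for some $m$ independent of $E$.

\textit{Step 2: returning to $B\otimes_Kk$.} Extend the $t_j$ to a transcendence basis of $k$. The $\partial/\partial t_j$ then extend to commuting derivations of $k$. Define a ring homomorphism
\[
\tau_w\colon k\to k[[w_1,\dots,w_e]],\qquad\tau_w(a)=\sum_{\nu\in\mathbb N^e}\partial^\nu(a)\,w^\nu/\nu!.
\]
The ring $K\otimes k$ is a localization of $k[w]$. Its natural flat map to $k[[w]]$ is $a\otimes b\mapsto\tau_w(a)b$.

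For a dg module $N$ over $B\otimes k$, put $\Phi(N)=N\otimes_{K\otimes k}k[[w]]$. Let $B$ act through $N$, and let $k$ act through $\tau_w$. These actions agree on $K$, so we obtain an exact functor $\Phi\colon D(B\otimes k)\to D(B\otimes_Kk)$ that preserves coproducts.

If the $w_j$ act locally nilpotently on $N$, then $\Phi(N)$ is $N$ with $a\in k$ acting as $\tau_w(a)$. In particular $\Phi(E)=E$. Thus $E$ is a summand of $\Phi(W\otimes_{\Pi[z]}G)$.

\textit{Step 3: removing the variables $z_j$.} Regard an object $V$ of $D(k\otimes\Pi)$ as a $k\otimes\Pi[z]$-module on which all $v_j$ vanish. Put $\Psi(V)=\Phi(V\otimes_{\Pi[z]}G)$.

Represent $W$ by a complex on which the $v_j$ are locally nilpotent. To do so, tensor a semifree resolution over $\Q[v]$ with $H^e_{(v)}(\Q[v])[-e]$. Do the same for $G$ and the $u_j$. Both are now complexes of vector spaces over $\Q(z)$. So $W\otimes_{\Pi[z]}G$ is the Koszul complex on $W\otimes_{\Q(z)}G$ for the differences of the two actions of $x,y_1,\dots,y_n$.

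On this complex $w_j=v_j-u_j$ is locally nilpotent. After applying $\Phi$, an element $a\in k$ therefore acts as
\begin{equation}\label{eq:taylor}
\tau_{v-u}(a)=\sum_\nu\tau_v(\partial^\nu a)\,(-u)^\nu/\nu!.
\end{equation}
Let $W^\tau$ be $W$ with the same action of $\Pi[z]$, but with $a\in k$ acting as $\tau_v(a)$. Then $t_j$ acts on $W^\tau$ as $z_j$, so $W^\tau$ is an object of $D(k\otimes\Pi)$. The complex $\Psi(W^\tau)$ is the same Koszul complex, and its $k$-action is again \eqref{eq:taylor}. Hence
\[
\Phi(W\otimes_{\Pi[z]}G)\cong\Psi(W^\tau).
\]

Since $x^m$ kills $H^*(W^\tau)$, Lemma~\ref{lem:level} with $\Lambda=k$ gives $E\in\Gen{\Psi(P_m)}_{n+1}$. It remains to see that $\Psi(P_m)$ is perfect. This object is an exact functor of $G$, so by Remark~\ref{rmk:finite} we may replace $G$ by the Koszul complex on $x,y,u$, which is $B$. Then $\Psi(P_m)$ is a finite sum of shifts of $B\otimes_Kk$.
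\end{proof}

\begin{corollary}\label{cor:coherent}
Let $X$ be separated and of finite type over a perfect field $k$. Let $\cA$ be a coherent algebra with global dimension $\leq n$ on an affine open cover, where $n\geq2$ if $\operatorname{char}k>0$. There is a perfect complex $G$ with $\Dq(\cA)=\Gen{G}_{n+1}$ and $\perf(\cA)=\langle G\rangle_{n+1}$.
\end{corollary}

\begin{proof}
The algebra is locally finitely presented, and it is smooth of dimension $\leq n$ by Lemma~\ref{lem:coherent}. Apply Theorem~\ref{thm:Ffinite} or Theorem~\ref{thm:zero}, and then pass to compact objects.
\end{proof}

\subsection{Azumaya algebras and orders}

The lower bound in (1) below follows Rouquier's argument for schemes \cite{Rouquier}.

\begin{corollary}\label{cor:exact}
Let $k$ be a perfect field and $d\geq0$, with $d\geq2$ if $\operatorname{char}k>0$.
\begin{enumerate}
\item Let $X$ be integral, separated, and of finite type and dimension $d$ over $k$. Let $\cA$ be a coherent algebra with nonzero semisimple generic stalk and with global dimension $\leq d$ on an affine open cover. Then $\dim\perf(\cA)=d$.
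\item If $\mathcal X$ is a smooth connected separated tame Deligne--Mumford stack of dimension $d$ over $k$ with quasi-projective coarse space, then $\dim\Db(\mathcal X)=d$.
\item Let $R$ be $F$-finite and regular. If $X\to\Spec R$ is quasi-compact, separated, surjective and smooth of pure relative dimension $n\geq2$, then $\dim\Db(X)=\dim X$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) The upper bound is Corollary~\ref{cor:coherent}. Suppose $\perf(\cA)=\langle G\rangle_m$. Choose a nonempty smooth affine open $U$ such that $A=\cA(U)$ is free over $\cO_X(U)$ and all $H^i(G|_U)$ are projective over $A$. This is possible because the generic stalk is semisimple. Then $G|_U\in\langle A\rangle_1$. Every perfect complex on $U$ is a summand of a restriction \cite[\S3]{DLM}, so $\perf(A)=\langle A\rangle_m$.

For a maximal ideal $\mathfrak n$ of $\cO_X(U)$, the Koszul resolution shows that $A/\mathfrak nA$ has projective dimension $d$. A module of projective dimension $d$ over a Noetherian ring $A$ does not lie in $\langle A\rangle_d$ \cite[Lemma 2.4]{KK}. Hence $m\geq d+1$.

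(2) Let $\pi\colon\mathcal X\to X$ be the coarse space. The stack is a global quotient \cite[Theorem 4.4]{Kresch}, so it has a generating vector bundle $\mathcal E$ \cite[Theorem 5.7]{OS}. Over each affine open of $X$, this bundle is a projective generator. Hence coherent sheaves on $\mathcal X$ are the coherent modules over $\cA=\pi_*\mathcal E\!nd(\mathcal E)$.

By tameness, Ext groups over an affine open of $X$ are the sections of the Ext sheaves. They vanish above degree $d$, and over the generic point they vanish above degree $0$. Thus $\Db(\mathcal X)\cong\perf(\cA)$, and (1) applies.

(3) Here $X$ is regular of dimension $n+\dim R$, so Theorem~\ref{thm:Ffinite} gives the upper bound. For the lower bound, restrict to an affine open of the same dimension. The Rouquier dimension of the perfect complexes over a regular ring is its Krull dimension \cite{Letz}.
\end{proof}

\begin{remark}\label{rmk:limits}
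One would like the conclusion of Corollary~\ref{cor:coherent} for every coherent algebra on a separated scheme of finite type over an arbitrary Noetherian ring. We do not prove this. Our arguments do not treat mixed characteristic, base rings such as $\Q[[t]]$, or regular algebras that fail to be smooth over the base. In positive characteristic they give two cones rather than one when $n=1$, because the auxiliary ring needs two skew variables. For bounded coherent complexes on curves and orbifold curves, one cone is known to suffice \cite{Orlov,BGR}.
\end{remark}

\end{document}
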